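# Removing the fundamental length: every additive net of local algebras is generated by point fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Haag–Kastler net in any spacetime dimension $d\ge2$ is generated by pointlike quantum fields if and only if it is additive. No phase space condition is assumed. The fields satisfy Soloviev's quasilocality axioms for every value $\ell>0$ of the fundamental length, so they are strictly local hyperfunction fields. Tempered fields do not suffice. An additive net has a complete set of finite-component Lorentz covariant point fields if and only if it has the Bisognano–Wichmann property. Without additivity, that property still turns observables of size $r$ into covariant fields with fundamental length $c_dr$. This realizes Soloviev's axioms in interacting two-dimensional models with prescribed S-matrices.

## 1. Introduction

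### 1.1 Previous results

Quantum field theory with a fundamental length $\ell$ goes back to Iofa, Fainberg and Soloviev [IF, FS]. We use the axioms of [S1, S2]; see [BN] for a variant. The examples in [S1, S2, BN] are Wick series of free fields. If the axioms hold for every $\ell>0$, the theory is strictly local in the sense of hyperfunctions [S1, §V], [NM]. Which quantum theories do these axioms describe, and when can the length be removed?

For a theory given by its local observables, this is the old problem of passing from Haag–Kastler nets to fields. The best results known to us are the following.

- Fredenhagen and Hertel [FH] recover from a net its fields with polynomial energy bounds. Their formula does not guarantee that nontrivial fields exist. See [Su, Wo] for related criteria.
- Bostelmann [Bos], following Haag and Ojima [HO], describes these fields as finite-component Wightman fields under a microscopic phase space condition. Even then the field content can be trivial.
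- For chiral conformal nets, Fredenhagen and Jörß [FJ] construct point fields. Henriques and Tener [HT] prove that every chiral conformal net with finite-dimensional energy eigenspaces comes from a unitary vertex operator algebra.

We give necessary and sufficient conditions in every dimension, without conformal symmetry or phase space assumptions.

### 1.2 Definitions

**Nets.** Let $\mathcal H$ be a separable Hilbert space with a continuous unitary representation $U$ of the proper orthochronous Poincaré group of $\mathbb R^d$, $d\ge2$. The translations $U(x)=e^{iP\cdot x}$ have spectrum in $\overline V_+$, and $H=P^0$. The Poincaré invariant unit vector $\Omega$ spans the translation invariant vectors. Write $\alpha_g=\operatorname{Ad}U(g)$ and $A(x)=\alpha_x(A)$.

A *net* is an isotonous, local, covariant family of von Neumann algebras $\mathcal A(O)$ indexed by open double cones. Put
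$$O_r=\{|x^0|+|\mathbf x|<r\},\qquad \mathcal R=\{x^1>|x^0|\}.$$
The algebra of a wedge is generated by the algebras of the double cones inside it. We assume that $\Omega$ is cyclic for $\mathcal A(\pm\mathcal R)$. Small double cones may have trivial algebras.

The net is *additive* if $O\subset\bigcup O_i$ implies $\mathcal A(O)\subset\bigvee\mathcal A(O_i)$. Then $\Omega$ is cyclic for every $\mathcal A(O)$, by the Reeh–Schlieder theorem.

Let $\Lambda_s$ be the boosts in the $01$-plane, with $U(\Lambda_s)=e^{isK}$. Let $S=J\Delta^{1/2}$ be the Tomita operator of $(\mathcal A(\mathcal R),\Omega)$. The *Bisognano–Wichmann property* (BW) is the identity $\Delta=e^{-2\pi K}$ [BW].

**Test functions.** Distances in $\mathbb C^m$ refer to the maximum norm. For $\Sigma\subset\mathbb R^m$ put
$$\|f\|_{\Sigma,l,N}=\sup\{(1+|z|)^N|f(z)|:\operatorname{dist}(z,\Sigma)<l\},\qquad \|f\|_{\Sigma,l}=\|f\|_{\Sigma,l,m+1}.$$
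Let $\mathcal T(\mathbb R^m)$ be the space of entire functions for which all these norms are finite; it is $A_\infty$ in [S1]. Write $\bar f(z)=\overline{f(\bar z)}$ and $\hat f(P)=\int f(x)U(x)\,dx$.

A functional $u$ on $\mathcal T$ is *$\ell$-carried by $\Sigma$* if $|u(f)|\le C\|f\|_{\Sigma,l,N}$ for some $C,N$ and $l<\ell$. By Hahn–Banach, this says that $u$ extends continuously to Soloviev's space $A_\ell(\Sigma)$.

**Fields.** A *field system* $\{\psi_i\}$ is given by continuous, translation covariant linear maps $\Psi_I:\mathcal T(\mathbb R^{dn})\to\mathcal H$, for $I=(i_1,\dots,i_n)$, such that $\Psi_\emptyset=\Omega$ and
$$\langle\Psi_{I'}(f'),\Psi_{iI}(g\otimes f)\rangle=\langle\Psi_{iI'}(\bar g\otimes f'),\Psi_I(f)\rangle.$$
Then $\psi_i(g)\Psi_I(f)=\Psi_{iI}(g\otimes f)$ defines hermitian fields on the span $\mathcal D_W$ of these vectors.

Let $W_I$ be the vacuum expectation values in the variables $\xi_j=x_j-x_{j+1}$. Let $W_I^{(j)}$ be the same expression with the factors $j,j+1$ replaced by their commutator. The system has *length $\ell$* if:

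- **(L1)** every $W_I$ is $\ell$-carried by $\mathbb R^{d(n-1)}$;
- **(L2)** every $W_I^{(j)}$ is $\ell$-carried by $V_{(j)}=\{\xi:\xi_j^2>0\}$.

These are axioms (a.7.1) and (a.7.2) of [S1]. If they hold for every $\ell>0$, we speak of *point fields*.

A *tensor system* consists of the components of finite-component Lorentz tensor fields. It inherits the remaining axioms (a.1)–(a.6), in their multicomponent form, from $(\mathcal H,U,\Omega)$. A system is *complete* if the vectors $\psi_i(f)\Omega$ are total in $\mathcal H$.

A bounded operator $B$ *commutes with the fields in $O$* if, for all $i$ and all $\Phi,\Phi'\in\mathcal D_W$, the functional
$$T(g)=\langle\psi_i(\bar g)\Phi,B\Phi'\rangle-\langle B^*\Phi,\psi_i(g)\Phi'\rangle\tag{1}$$
is $\ell$-carried by $O^c=\mathbb R^d\setminus O$ for every $\ell>0$. The system is *affiliated* with the net if every $B\in\mathcal A(O)'$ has this property, for every $O$. It *generates* the net if, for every $O$,
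$$\mathcal A(O)'=\{B:\ B\text{ commutes with the fields in }O\}.$$

### 1.3 Results

**Theorem A.** *A net is generated by a system of point fields if and only if it is additive. The system can then be chosen complete.*

**Theorem B.** *An additive net has a complete affiliated tensor system of point fields if and only if it satisfies BW. In that case the generating system of Theorem A can be chosen to contain one.*

**Theorem C.** *There is a constant $c_d$, depending only on $d$, with the following property. Let a net satisfy BW and let $r>0$. Every self-adjoint $A\in\mathcal A(O_r)$ determines a sequence of tensor fields such that:*

1. *each component $\varphi$ satisfies $\|e^{-rH}\varphi(0)e^{-rH}\|\le\|A\|$;*
2. *between vectors of bounded energy, $A$ is a limit of finite linear combinations of the $\varphi(0)$;*
3. *the fields obtained from all such $A$, together with the fields $A(x)$, form a system of length $c_dr$.*

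*If $\Omega$ is cyclic for $\mathcal A(O_r)$, these tensor fields form a complete system.*

Two consequences are immediate.

*Massive theories.* Mund [Mu] proves BW in $d=4$ for asymptotically complete massive theories with isolated mass shells and no accidental degeneracies. Every additive net in his class therefore has a complete system of tensor point fields.

*Interacting models.* In $d=2$, let $S_2$ be a unitary, crossing symmetric scalar two-particle S-matrix. Suppose it is bounded and analytic on a strip slightly larger than the physical one, and $S_2(0)=-1$. By [Le, AL] there is a net with this factorizing S-matrix which satisfies BW and has $\Omega$ cyclic for large double cones. Theorem C gives each of these models a complete system of covariant fields obeying the two-dimensional version of all of Soloviev's axioms. No convergence of form factor series is needed.

Section 7 shows that hyperfunctions cannot be replaced by tempered distributions in Theorem A. We do not construct an interacting four-dimensional net.

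The proof has three ingredients. An interpolation norm controls quasilocality (§2). A Runge-type theorem approximates observables by observables in arbitrarily small regions (§3). Modular theory lets us average observables over Euclidean rotations (§4). A Mittag-Leffler iteration combines them (§5).

We use two standard facts about hyperfunctions; see [S1, §V], [NM] and [Hö, Ch. 9].

- **(H1)** A functional that is $\ell$-carried by $\mathbb R^d$ for all $\ell>0$ is a Fourier hyperfunction. It vanishes in a double cone $O$ exactly when it is $\ell$-carried by $O^c$ for all $\ell>0$. Vanishing is a local property.
- **(H2)** If functions holomorphic in $\mathbb R^d\pm iV_+$ have equal hyperfunction boundary values on an open set, they continue each other across that set.

## 2. A norm that controls quasilocality

Let $\mathcal D$ be the space of vectors of bounded energy. As in [FH], we work with sesquilinear forms $\phi$ on $\mathcal D$. Put
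$$\|\phi\|_\tau=\|e^{-\tau H}\phi e^{-\tau H}\|,\qquad N_\tau(A)=(\|A\|\,\|A\|_\tau)^{1/2}.$$
Let $\mathcal F_\tau$ consist of the forms $\phi=\sum_nA_n$ with $A_n\in\mathcal A(O_\tau)$ and $\sum_n N_\tau(A_n)<\infty$. Let $[\phi]_\tau$ be the infimum of these sums.

Then $\|\phi\|_\tau\le[\phi]_\tau$, and $\mathcal A(O_\tau)$ is dense in $\mathcal F_\tau$. For $\tau'<\tau$, the inclusion $\mathcal F_{\tau'}\subset\mathcal F_\tau$ is contractive.

For a tuple $\boldsymbol\phi=(\phi_1,\dots,\phi_n)$ of bounded operators, put
$$\Psi_{\boldsymbol\phi}(f)=\int\phi_1(x_1)\cdots\phi_n(x_n)\Omega\,f(x)\,dx.$$
Let $X_j=e^{-\tau H}\phi_je^{-\tau H}$ and let $e_0$ be the unit time vector. For any $y\ge0$, a contour shift gives
$$e^{yH}\Psi_{\boldsymbol\phi}(f)=\int X_1(x_1)\cdots X_n(x_n)\Omega\,f(z)\,dx,\qquad z_j=x_j+i\big(y+(2j-1)\tau\big)e_0.\tag{2}$$
Thus $\Psi_{\boldsymbol\phi}$ extends by continuity to $\phi_j\in\mathcal F_\tau$, consistently for different $\tau$. The hermitian elements of $\mathcal F_\tau$ form a field system. Also by continuity,
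$$U(\Lambda)\Psi_{\boldsymbol\phi}(f)=\Psi_{\alpha_\Lambda\boldsymbol\phi}(f\circ\Lambda^{-1}).$$

**Lemma 1.** *Let $\Sigma\subset\mathbb R^m$, and write points as $(t,x')$. Let $G_\pm(t,x')$ be continuous for $0\le\pm\operatorname{Im}t\le2\tau$ and holomorphic in $t$ in the interior. Suppose that:*

- *$|G_\pm|\le M_0$ everywhere;*
- *$|G_\pm|\le M_1\le M_0$ for $\operatorname{Im}t=\pm2\tau$;*
- *$G_+=G_-$ at real points at distance greater than $2\tau$ from $\Sigma$.*

*Then*
$$\Big|\int_{\mathbb R^m}(G_--G_+)f\Big|\le C(m,\tau)\,(M_0M_1)^{1/2}\,\|f\|_{\Sigma,8\tau}.$$

*Proof.* Fix $x'$. Let $E$ be the union of those intervals $[j\tau,(j+1)\tau]$, $j\in\mathbb Z$, that contain a point $t$ with $\operatorname{dist}((t,x'),\Sigma)\le4\tau$. Outside $E$ the integrand vanishes. Put $G=G_\pm$ in the two half-strips. By Cauchy's theorem, the $t$-integral equals the integral of $Gf$ over the boundary of $E+i[-2\tau,2\tau]$.

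On the horizontal sides, $|G|\le M_1$. A vertical side lies over a point $t_0$ with $\operatorname{dist}((t_0,x'),\Sigma)>4\tau$. By Morera's theorem, $G$ is holomorphic in the square of centre $t_0$ and side $4\tau$.

The harmonic measure of the horizontal sides of this square equals $1/2$ on the diagonals, by symmetry. Hence it is at least $1/2$ on the vertical midline. The two-constants theorem gives $|G|\le(M_0M_1)^{1/2}$ there.

The contour stays within $7\tau$ of $\Sigma$. It lies in a fixed grid of two lines and of vertical segments over $\tau\mathbb Z$. The weight $(1+|z|)^{-m-1}$ is integrable over this grid times $\mathbb R^{m-1}$. ∎

**Proposition 2.** *Consider hermitian forms in $\mathcal F_\tau$. In each of the following bounds, $M$ is the product of the norms $[\,\cdot\,]_\tau$ of all forms involved, times a constant depending only on $d$, $\tau$ and their number.*
$$\|\Psi_{\boldsymbol\phi}(f)\|\le M\|f\|_{\mathbb R^{dn},(2n+3)\tau},\tag{E1}$$
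$$|W_{\boldsymbol\phi}(f)|\le M\|f\|_{\mathbb R^{d(n-1)},12\tau},\tag{E2}$$
$$|W^{(j)}_{\boldsymbol\phi}(f)|\le M\|f\|_{V_{(j)},12\tau},\tag{E3}$$
$$|T(g)|\le M\|B\|\,\|g\|_{O^c,12\tau}\,\|f\|\,\|f'\|.\tag{E4}$$
*In (E4), $B\in\mathcal A(O)'$, $\Phi=\Psi_{\boldsymbol\phi}(f)$ and $\Phi'=\Psi_{\boldsymbol\phi'}(f')$, and $f,f'$ carry the norms in (E1).*

*Proof.* (E1) and (E2) follow from the contour shift (2). Taking $y=3\tau$ shows that (E1) also bounds $e^{3\tau H}\Psi_{\boldsymbol\phi}(f)$. By multilinearity, it suffices to prove (E3) and (E4) for operators in $\mathcal A(O_\tau)$, with $N_\tau$ in place of $[\,\cdot\,]_\tau$.

For (E3), let $G_-=\langle\Omega,A_1(x_1)\cdots A_n(x_n)\Omega\rangle$. Let $G_+$ be the same function with factors $j,j+1$ exchanged. Shift every difference variable except $\xi_j$ by $-4i\tau e_0$, and put $t=\xi_j^0$.

Between neighbouring operators stands $U(-\zeta)$, where $\zeta$ is the difference of their positions. In $G_+$, the differences around the exchanged pair are
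$$\xi_{j-1}+\xi_j,\qquad-\xi_j,\qquad\xi_j+\xi_{j+1},$$
with the obvious omissions at the ends. So all differences in $G_\pm$ have $\operatorname{Im}\zeta^0\le0$ when $0\le\pm\operatorname{Im}t\le2\tau$. They all have $\operatorname{Im}\zeta^0\le-2\tau$ when $\operatorname{Im}t=\pm2\tau$.

For real $t$, locality gives $G_+=G_-$ at distance greater than $2\tau$ from $V_{(j)}$. Apply Lemma 1 with $M_0=\prod\|A_i\|$ and $M_1=\prod\|A_i\|_\tau$. The preliminary shift enlarges $8\tau$ to at most $12\tau$.

For (E4), take $G_-=\langle\Phi,A(x)B\Phi'\rangle$, $G_+=\langle\Phi,BA(x)\Phi'\rangle$ and $t=x^0$. Lemma 1 applies with $\Sigma=O^c$ and
$$M_0=\|A\|\,\|B\|\,\|e^{3\tau H}\Phi\|\,\|e^{3\tau H}\Phi'\|.$$
Here $M_1$ is the same product with $\|A\|_\tau$ in place of $\|A\|$. ∎

In particular, the hermitian elements of $\mathcal F_\tau$ form a system of length $13\tau$.

We say that $\phi^m\to0$ *at scale $\tau$* if $\sup_m[\phi^m]_\tau<\infty$ and $e^{-\tau H}\phi^me^{-\tau H}\to0$ strongly. This implies convergence at every larger scale.

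In (E1)–(E4), replace each test function norm $\|\cdot\|_{\Sigma,l,N}$ by $\|\cdot\|_{\Sigma,l+\tau,N+1}$. We call the best constant in the resulting inequality the *size at scale $\tau$* of the functional. In (E4), $O$ is fixed and $B$ ranges over $\mathcal A(O)'$.

**Lemma 3.** *Suppose that each form in one of these functionals is either fixed or runs through a sequence tending to zero at scale $\tau$. If at least one is of the second kind, the size tends to zero.*

*Proof.* By (2) and dominated convergence, the functionals tend to zero on fixed test functions. For (E4) this is uniform in $\|B\|\le1$. They obey the bounds of Proposition 2 uniformly. By Montel's theorem and the extra weight, the unit ball of each enlarged norm is totally bounded in the original norm. So the convergence is uniform on these unit balls. ∎

## 3. A Runge theorem for local algebras

The next lemma adapts the subharmonicity argument behind Kashiwara's "watermelon" theorem in analytic microlocal analysis.

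**Lemma 4.** *Let $\lambda$ be a linear functional on $\mathcal A(O_{2r})$ with*
$$|\lambda(A)|\le C\|A\|^{3/4}\|A\|_{2r}^{1/4}.\tag{3}$$
*Let $e\in V_+$, and let $C_1,C_2$ be bounded operators. Suppose that $B(t)=C_1U(te)C_2U(-te)$ is norm continuous and lies in $\mathcal A(O_{2r})$ for $t$ in an open interval $I$. If $u(t)=\lambda(B(t))$ vanishes on an open subinterval, it vanishes on $I$.*

*Proof.* It suffices to show that if $u$ vanishes on one side of a point of $I$, then it vanishes near that point. Take the point to be $0$ and the side to be the left. The other case is the mirror image.

Choose $\eta>0$ such that $[-\eta,\eta]\subset I$, $u=0$ on $[-\eta,0]$, and $\eta P\cdot e\le2rH$. Then $e^{-2rH}B(t)e^{-2rH}$ has a bounded holomorphic extension to $0<\operatorname{Im}t<\eta$, strongly continuous up to the boundary. For $z=x+iy$ and $\kappa>0$, put
$$B_\kappa(z)=\int_{-\eta}^\eta e^{-\kappa(z-t)^2}B(t)\,dt,\qquad u_\kappa(z)=\lambda(B_\kappa(z))=\int_0^\eta e^{-\kappa(z-t)^2}u(t)\,dt.$$
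With constants independent of $\kappa$, both $\|B_\kappa(z)\|$ and $|u_\kappa(z)|$ are at most $Ce^{\kappa y^2}$. For $x\le0$ we have $|u_\kappa(z)|\le Ce^{\kappa(y^2-x^2)}$.

For $z=iy$ with $0\le y\le\eta$, deform the integration path to
$$-\eta\to-\eta+iy\to\eta+iy\to\eta.$$
The Gaussian has modulus at most one on this path, so $\|B_\kappa(iy)\|_{2r}\le C$. By (3), $|u_\kappa(iy)|\le Ce^{3\kappa y^2/4}$.

Taking a common constant $C$, the subharmonic functions $w_\kappa=\kappa^{-1}\log|u_\kappa/C|+x^2-y^2$ satisfy
$$w_\kappa\le x^2,\qquad w_\kappa\le0\ \text{ for }x\le0,\qquad w_\kappa(iy)\le-y^2/4\ \text{ for }0\le y\le\eta.$$
In the left half-disc of radius $\eta$, it follows that $w_\kappa\le-h$ for one positive harmonic function $h$ independent of $\kappa$. By the Hopf lemma, $h\ge c|x|$ near $0$, with $c>0$.

On a small circle $|z|=\rho$, therefore, $w_\kappa\le\rho^2$ on the right half and $w_\kappa\le-c|x|$ on the left half. This majorant has mean $\rho^2/2-c\rho/\pi$, which is negative for small $\rho$. Its Poisson integral shows that $w_\kappa\le-\gamma<0$ near $0$, uniformly in $\kappa$. Hence $u(x)=\lim_{\kappa\to\infty}\sqrt{\kappa/\pi}\,u_\kappa(x)=0$ near $0$. ∎

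**Proposition 5.** *Let the net be additive and let $r,r'>0$. Let $q$ be a seminorm on $\mathcal A(O_{2r})$ with $q(A)\le C\|A\|^{3/4}\|A\|_{2r}^{1/4}$. For every self-adjoint $A\in\mathcal A(O_r)$ there are self-adjoint $Q_m\in\mathcal A(O_{2r})$ and $B_m\in\mathcal A(O_{r'})$ such that*
$$\|Q_m\|\le\|A\|,\qquad Q_m\to A\text{ strongly},\qquad q(Q_m-B_m)\to0.$$

*Proof.* Replacing $q(A)$ by $q(A)+q(A^*)$, we may assume that $q$ is invariant under adjoints. Choose $\delta<\min(r,r'/2)$. Let $\mathfrak P\subset\mathcal A(O_{2r})$ be the $*$-algebra spanned by the products
$$A_1(x_1)\cdots A_p(x_p),\qquad x_i\in O_r,$$
where the $A_i\in\mathcal A(O_\delta)$ are norm continuous under translations.

By smearing, $\mathfrak P''$ contains $\mathcal A(O_{\delta/2}+x)$ for every $x\in O_r$. By additivity it contains $\mathcal A(O_r)$. Kaplansky's density theorem supplies the $Q_m$ in $\mathfrak P$. It remains to show that $\mathfrak P$ lies in the $q$-closure of $\mathcal A(O_{r'})$, since we can then take self-adjoint parts.

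Let $\lambda$ be a $q$-continuous functional vanishing on $\mathcal A(O_{r'})$. The function
$$u(x_1,\dots,x_p)=\lambda(A_1(x_1)\cdots A_p(x_p))$$
on $O_r^p$ vanishes on $O_\delta^p$. Along any direction $(0,\dots,0,e,\dots,e)$ with $e\in V_+$, it has the form in Lemma 4.

Suppose a segment in $O_r^p$ has such a direction and meets the interior of the zero set of $u$. Applying Lemma 4 to nearby parallel segments shows that it lies entirely in that interior. These directions span $\mathbb R^{dp}$, so polygons made of such segments join any two points of $O_r^p$. Thus $u=0$, and Hahn–Banach finishes the proof. ∎

## 4. Euclidean rotations of local observables

Assume BW throughout this section. Let $G$ be the proper orthochronous Lorentz group and $G_{\mathbb C}\cong SO(d,\mathbb C)$ the proper complex Lorentz group. Let $G_E\cong SO(d)$ be the subgroup preserving $i\mathbb R\times\mathbb R^{d-1}$.

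We use Borchers' theorem [Bo]: $JU(x)J=U(-x)$ for $x$ in the $01$-plane. That modular operators of nested wedges produce energy damping is familiar from [BDL].

**Lemma 6.** *For $A\in\mathcal A(O_r)$, the function $s\mapsto\alpha_{\Lambda_s}(A)$ extends to an entire, $2\pi i$-periodic family of forms on $\mathcal D$. It satisfies $\|\alpha_{\Lambda_s}(A)\|_\tau\le\|A\|$ for $\tau\ge re^{|\operatorname{Re}s|}$.*

*Proof.* Put $a=re_1$, $\mathcal M_1=\mathcal A(\mathcal R-a)$ and $\mathcal M_2=\mathcal A(\mathcal R+a)$. Let $S_i=J_i\Delta_i^{1/2}$ be their Tomita operators. We use only that $A\in\mathcal M_1\cap\mathcal M_2'$.

For $B\in\mathcal M_2$ we have $S_1AB\Omega=B^*A^*\Omega=A^*S_2B\Omega$. Taking closures gives
$$\Delta_1^{1/2}A=J_1A^*J_2\,\Delta_2^{1/2}\quad\text{on }D(\Delta_2^{1/2}).$$
Apply the three lines theorem between vectors of compact spectral support for $\log\Delta_i$. It shows that
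$$F(s)=\Delta_1^{-is/2\pi}A\,\Delta_2^{is/2\pi}$$
extends holomorphically to $0<\operatorname{Im}s<\pi$, weakly continuously up to the boundary. Moreover $\|F(s)\|\le\|A\|$ and $F(i\pi)=J_1A^*J_2$.

For real $s$, BW gives
$$\alpha_{\Lambda_s}(A)=U(a-\Lambda_sa)\,F(s)\,U(a-\Lambda_sa).$$
The right side continues the left side to the strip, as a form on $\mathcal D$. The stated bound follows from $|P\cdot\operatorname{Im}\Lambda_sa|\le re^{|\operatorname{Re}s|}H$.

Borchers' theorem gives $J_1=U(-2a)J$ and $J_2=JU(-2a)$. So the value at $i\pi$ is $JA^*J$, and the value at $t+i\pi$ is $\alpha_{\Lambda_t}(JA^*J)$. The same theorem gives $J\mathcal M_1J=\mathcal M_2'$, so $JA^*J$ again lies in $\mathcal M_1\cap\mathcal M_2'$. We can therefore repeat the construction and glue the strips by Morera's theorem. After two strips we return to $A$. ∎

**Proposition 7.** *For $A\in\mathcal A(O_r)$, the function $g\mapsto\alpha_g(A)$ extends from $G$ to a holomorphic family of forms on $G_{\mathbb C}$.*

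*Proof.* *Step 1: products of boosts.* We use Bernstein's argument for separate analyticity. The $G$-conjugates of the generator of $\Lambda_s$ span the Lie algebra. For a word $w=(X_1,\dots,X_N)$ in these conjugates, put
$$\mu_w(\zeta)=e^{\zeta_1X_1}\cdots e^{\zeta_NX_N}.$$
For $\nu\in\mathbb Z^N$, and with the cosine taken componentwise, define
$$A_\nu=(2\pi)^{-N}\int_{[0,2\pi]^N}e^{-i\nu\cdot u}\,\alpha_{\mu_w(\cos u)}(A)\,du.$$
For $g$ in a compact subset of $G$, there is $c$ with $gO_r\subset O_{cr}$ and $\|\alpha_g\phi\|_{c\tau}\le\|\phi\|_\tau$. Hence
$$A_\nu\in\mathcal A(O_{c_wr}),\qquad\|A_\nu\|\le\|A\|,\qquad\|A_\nu\|_{c_wr}\le\|A\|_r.\tag{4}$$

If only $\zeta_j$ is complex, then $\mu_w(\zeta)=g\Lambda_{\zeta_j}g'$ with real $g,g'$, and Lemma 6 applies to $\alpha_{g'}(A)$. Choose $j$ with $|\nu_j|=|\nu|$ and shift $u_j$ by $\pm ib$. For every $b>0$ we obtain
$$\|A_\nu\|_{c_w(b)r}\le e^{-b|\nu|}\|A\|.\tag{5}$$
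The constants $c_w\le c_w(b)$ do not depend on the net or on $r$.

Consequently $\sum_\nu e^{i\nu\cdot u}A_\nu$ converges locally uniformly on $\mathbb C^N$, as a form on $\mathcal D$. It is even and periodic in each $u_j$, so it is an entire function of $\zeta=\cos u$. It equals $\alpha_{\mu_w(\zeta)}(A)$ on $[-1,1]^N$, and hence on $\mathbb R^N$ by separate analyticity.

*Step 2: monodromy.* Let $\mathcal E$ be the space of functions $f$ on $G$ such that $f\circ\mu_w$ has an entire extension for every word $w$. Every element of $G$ is a product of boosts, so $\mathcal E$ is translation invariant.

Fix a word $w_0$ that is a basis of the Lie algebra. Then $\mu_{w_0}$ is a chart of $G_{\mathbb C}$ near $1$. For $g=\mu_{w_0}(\zeta)$, let $(T_gf)(h)$ be the value at $\zeta$ of the entire extension of $t\mapsto f(h\mu_{w_0}(t))$. The words $ww_0$ show that $T_gf\in\mathcal E$.

Near $1$ we have $T_gT_{g'}=T_{gg'}$. Indeed, both sides, applied to $f$ and evaluated at $h$, are holomorphic in $(g,g')$ and agree for real arguments. By the monodromy principle, $T$ extends to a homomorphism from the universal cover of $G_{\mathbb C}$ to $GL(\mathcal E)$. Then $\tilde f(g)=(T_gf)(1)$ is a holomorphic continuation of $f$ to that cover.

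By Step 1, this applies to the matrix elements of $\alpha_g(A)$. The loop $\Lambda_{i\theta}$, $0\le\theta\le2\pi$, generates $\pi_1(G_{\mathbb C})$. By the periodicity in Lemma 6, $\tilde f$ is invariant under the corresponding deck transformation at real points, hence everywhere. So $\tilde f$ descends to $G_{\mathbb C}$. ∎

Uniqueness of continuation gives $\alpha_h(\alpha_gA)=\alpha_{hg}(A)$ for $h\in G$, and $\alpha_g(A)^*=\alpha_{\bar g}(A^*)$. For $\chi\in C(G_E)$, with normalized Haar measure, define
$$\Pi_\chi A=\int_{G_E}\chi(R)\,\alpha_R(A)\,dR.$$

**Proposition 8.** *There are constants $c\ge1$ and $C$, depending only on $d$, such that for $A\in\mathcal A(O_r)$,*
$$[\Pi_\chi A]_{cr}\le C\|\chi\|_\infty\|A\|^{3/4}\|A\|_r^{1/4}.$$
*If a bounded sequence $A^m\in\mathcal A(O_r)$ tends strongly to zero, then $\Pi_\chi A^m\to0$ at scale $cr$.*

*Proof.* The group $G_{\mathbb C}$ is connected and $G_E$ is compact. So there are a power $w$ of the word $w_0$ and a compact set $Z\subset\mathbb C^N$ with $G_E\subset\mu_w(\cos Z)$. Choose a Borel map $u:G_E\to Z$ with $R=\mu_w(\cos u(R))$. Integrating the series from Step 1 gives
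$$\Pi_\chi A=\sum_\nu\beta_\nu A_\nu,\qquad|\beta_\nu|\le\|\chi\|_\infty e^{a|\nu|},$$
where the constant $a$ depends only on $d$, and the $\beta_\nu$ do not depend on $A$.

Take $b=4a+4$ and $c=c_w(b)$. The geometric mean of the damped bounds in (4) and (5) gives
$$\|A_\nu\|_{cr}\le e^{-b|\nu|/2}(\|A\|\,\|A\|_r)^{1/2}.$$
Thus $N_{cr}(A_\nu)\le e^{-(a+1)|\nu|}\|A\|^{3/4}\|A\|_r^{1/4}$. Summing proves the first claim.

For the second claim, each $A_\nu^m$ tends strongly to zero by dominated convergence. The tails of the series are uniformly small in $\mathcal F_{cr}$. ∎

### Proof of Theorem C

For self-adjoint $A\in\mathcal A(O_r)$ and $\sigma=0,1,2,\dots$, define the finite matrix of forms
$$\Pi^\sigma A=\int_{G_E}R^{\otimes\sigma}\,\alpha_R(A)\,dR.\tag{6}$$
Its entries are hermitian, because $R\mapsto\bar R$ preserves $G_E$ and its Haar measure.

The function $g\mapsto\int(gR)^{\otimes\sigma}\alpha_{gR}(A)\,dR$ is holomorphic on $G_{\mathbb C}$ and constant on $G_E$. It is therefore constant. For $h\in G$ this says
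$$\alpha_h(\Pi^\sigma A)=(h^{-1})^{\otimes\sigma}\,\Pi^\sigma A.$$
So each column is a tensor field of rank $\sigma$. All entries lie in $\mathcal F_{cr}$, as does $A$. Proposition 2 gives statement 3 with $c_d=13c$.

Every $R\in G_E$ has the form $k\Lambda_{i\theta}k'$ with spatial rotations $k,k'$. Lemma 6 therefore gives $\|\alpha_R(A)\|_r\le\|A\|$. The entries of $R$ have modulus at most one, which proves statement 1.

Polynomials in the entries of $R$ are dense in $C(G_E)$. Choose polynomials $\chi_m$ whose uniform distance from an approximate identity tends to zero. Then $\Pi_{\chi_m}A\to A$ as forms on $\mathcal D$, which is statement 2.

Finally, let $\Phi$ be orthogonal to $\varphi(f)\Omega$ for all $f$ and all entries $\varphi$ of all $\Pi^\sigma A$. For $\hat f\in C_c^\infty$, the vector $\hat f(P)^*\Phi$ lies in $\mathcal D$. Statement 2 gives $\Phi\perp\hat f(P)A\Omega$, and hence
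$$\Phi\perp A\Omega.\tag{7}$$
This proves completeness. ∎

## 5. Removing the length

Let the net be additive. We construct a complete generating system of point fields. If BW holds, it will contain a complete tensor system.

We use a label $\sigma=*$ with $\Pi^*A=A$. If BW holds, we also use the labels $\sigma=0,1,2,\dots$ from (6). The conclusions of Proposition 8 hold trivially for $\Pi^*$; without BW, take $c=1$. Put
$$\tau_k=2^{-k},\qquad r_k=\tau_k/(2c),\qquad k\ge0.$$

Apply Proposition 5 with $r=r_k$, and with $q(A)$ the sum of the norms $[\,\cdot\,]_{\tau_k}$ of the entries of $\Pi^\sigma A$. Together with Proposition 8, this gives:

**(R)** For self-adjoint $D\in\mathcal A(O_{r_k})$ and each label $\sigma$, there are self-adjoint $B_j\in\mathcal A(O_{r_{k+1}})$ such that $\Pi^\sigma(D-B_j)\to0$ at scale $\tau_k$.

Without a phase space condition we only have strong convergence here. We therefore first build Banach spaces of fields in which (R) becomes approximation in norm.

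### Step 1: atoms

Choose a countable strongly dense subset $\mathcal S_k$ of the self-adjoint part of $\mathcal A(O_{r_k})$. We construct a sequence of triples $(k,\sigma,D)$, called *atoms*, with $D=D^*\in\mathcal A(O_{r_k})$. We call $k$ the *level* of the atom, and the entries of $\Pi^\sigma D$ its *components*. We require:

- **(A1)** For all $k$, $\sigma$ and $A\in\mathcal S_k$, some $(k,\sigma,\varepsilon A)$ with $\varepsilon>0$ is an atom.
- **(A2)** For each atom $(k,\sigma,D)$ and each integer $m\ge1$, there are atoms $(k,\sigma,D')$ and $(k+1,\sigma,D'')$, and a number $M>0$, with $D=m^{-1}D'+MD''$.
- **(A3)** Fix $k$, the number of forms, and a double cone with rational vertices. The functionals (E1)–(E4) built from components of atoms of level at least $k$ have uniformly bounded sizes at scale $\tau_k$.

Requirements (A1) and (A2) are countably many tasks, and each new atom adds countably many more. Schedule them so that every task is eventually treated.

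For a task in (A1), add $\varepsilon A$ with $\varepsilon$ small. For a task in (A2), use (R) and add $D'=m(D-B_j)$ with $j$ large. Then add $D''=\varepsilon B_j$ with $\varepsilon$ small. In every case, a new atom of level $k$ is selected from a sequence whose components tend to zero at scale $\tau_k$.

Enumerate the rational double cones. When selecting the $i$-th atom, consider all functionals that:

- involve at most $i$ forms, all taken from the first $i$ atoms;
- involve at least one component of the $i$-th atom;
- in case (E4), use one of the first $i$ rational double cones.

Require each to have size at most one at every scale $\tau_k$ with $k$ at most the lowest level involved. These are finitely many conditions, and Lemma 3 lets us satisfy them.

For the fixed data in (A3), all but finitely many of the functionals then have size at most one. This proves (A3).

### Step 2: the fields

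List the components of the atoms as $\delta_1,\delta_2,\dots$. For real sequences $a^1,\dots,a^n\in\ell^1$, put
$$\Psi_{a^1\cdots a^n}(f)=\sum_{i_1,\dots,i_n} a^1_{i_1}\cdots a^n_{i_n}\,\Psi_{\delta_{i_1}\cdots\delta_{i_n}}(f).$$
The sum converges by (A3) and defines a field system. Identify two sequences if they can be exchanged in all these expressions. The sequences identified with zero form a closed subspace. Finite linear relations among the forms $\delta_i$ remain valid in the quotient.

Let $Y_k$ be the space of fields represented by sequences supported on components of level at least $k$, with the quotient $\ell^1$-norm. These are real Banach spaces with contractive inclusions $Y_{k+1}\subset Y_k$. Hence
$$Y=\bigcap_kY_k$$
is a Fréchet space. It will be our field system.

By (A3), fields in $Y_k$ satisfy (L1) and (L2) for every $\ell>13\tau_k$. So $Y$ is a system of point fields.

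To check affiliation, let $B\in\mathcal A(O)'$ and $\ell>0$. Choose a rational double cone $O_1\subset O$ containing all points at distance at least $\ell/2$ from $O^c$. Then $B\in\mathcal A(O_1)'$. Applying (A3) to $O_1$, with $13\tau_k<\ell/2$, shows that (1) is $\ell$-carried by $O^c$.

### Step 3: Mittag-Leffler approximation

We claim that the components of any atom $(k,\sigma,D_0)$ lie in the $Y_k$-closure of $Y$.

Fix $\varepsilon>0$ and put $M_0=1$. Apply (A2) repeatedly, each time with $m$ large. This gives atoms $(k+j,\sigma,D_j)$ and $(k+j,\sigma,D_j')$, and numbers $M_j>0$, with
$$M_jD_j=\varepsilon_jD_j'+M_{j+1}D_{j+1},\qquad0<\varepsilon_j\le2^{-j-1}\varepsilon.$$
For every $p$ we then have, entry by entry,
$$\psi:=\Pi^\sigma D_0-\sum_{j\ge0}\varepsilon_j\Pi^\sigma D_j'=M_p\Pi^\sigma D_p-\sum_{j\ge p}\varepsilon_j\Pi^\sigma D_j'.$$
The last expression has entries in $Y_{k+p}$. Thus the entries of $\psi$ lie in $Y$. They are within $\varepsilon$ of those of $\Pi^\sigma D_0$ in $Y_k$, which proves the claim. If $\sigma\ne*$, the columns of $\psi$ are tensor fields, because covariance holds term by term.

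Fix a Gaussian $f_0$. By (A1) and the claim, the closed span of $\{\psi(f_0)\Omega:\psi\in Y\}$ contains $\hat f_0(P)A\Omega$ for all $A\in\mathcal S_0$. The vectors $A\Omega$ are total, and $\hat f_0(P)$ is bounded with dense range. So this span is $\mathcal H$, and $Y$ is complete.

If BW holds, a vector orthogonal to $\psi(f)\Omega$ for all tensor fields in $Y$ is orthogonal to all $(\Pi^\sigma A)(f)\Omega$ with $A\in\mathcal S_0$ and $\sigma\ge0$. By (7), it is zero. This proves the "if" part of Theorem B.

### Step 4: the fields generate the net

Let $B$ commute with the fields of $Y$ in $O$, and fix $\ell>0$. Consider the functional (1) for $\psi\in Y$, with $\Phi=\psi'(f_0)\Omega$ and $\Phi'=\psi''(f_0)\Omega$. For fixed $g$, it is trilinear in $(\psi,\psi',\psi'')$ and continuous for the norm of $Y_0$.

The closed sets
$$\{(\psi,\psi',\psi'')\in Y^3:\ |T(g)|\le p\|g\|_{O^c,\ell,p}\text{ for all }g\},\qquad p=1,2,\dots,$$
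cover $Y^3$. By Baire's theorem, one of them has an interior point. Trilinearity then gives $k$ and $C$ such that
$$|T(g)|\le C\|\psi\|_{Y_k}\|\psi'\|_{Y_k}\|\psi''\|_{Y_k}\|g\|_{O^c,\ell,p}$$
on all of $Y^3$.

By (A1) and Step 3, we can let $\psi$ converge in $Y_k$ to any $A\in\mathcal S_k$. The bounded continuous function $v(x)=\langle\Phi,[A(x),B]\Phi'\rangle$ therefore satisfies
$$\Big|\int vg\Big|\le C'\|g\|_{O^c,\ell,p}.$$

Suppose $\operatorname{dist}(x,O^c)>(d+1)\ell$, and take
$$g_\kappa(z)=(\kappa/\pi)^{d/2}\exp\Big(-\kappa\sum_\mu(z_\mu-x_\mu)^2\Big).$$
Within distance $\ell$ of $O^c$ we have $|\operatorname{Re}z-x|>d\ell$, so the real part of the sum is at least $|\operatorname{Re}z-x|^2/2$. Thus $\|g_\kappa\|_{O^c,\ell,p}\to0$ as $\kappa\to\infty$, and $v(x)=0$.

The vectors $\Phi,\Phi'$ range over a total set. So $B$ commutes with $\mathcal A(O_{r_k}+x)$ for every such $x$. Since $\ell$ was arbitrary, every point of $O$ lies in a double cone whose algebra commutes with $B$. By additivity, $B\in\mathcal A(O)'$. Hence $Y$ generates the net.

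### Necessity of additivity

Conversely, suppose a system of point fields generates a net. Let $O\subset\bigcup O_i$, and let $B$ commute with every $\mathcal A(O_i)$. Each hyperfunction (1) vanishes in every $O_i$, and hence in $O$ by (H1). So $B\in\mathcal A(O)'$, and the net is additive. This completes the proof of Theorem A. ∎

## 6. Tensor point fields imply BW

It remains to prove the "only if" part of Theorem B. We adapt the argument of [BW] to fields that need not admit compactly supported test functions. Assume a complete affiliated tensor system of point fields.

**Analytic vectors.** Translation covariance gives $\hat g(P)\psi(f)\Omega=\hat f(P)\psi(g)\Omega$. Hence $\|\psi(f)\Omega\|^2=\int|\hat f|^2d\mu$ for a positive measure $\mu$ on $\overline V_+$.

Apply (L1), with $d\ell<\tau$, to functions whose Fourier transforms are $\exp(-\tau(1+\sum p_\mu^2)^{1/2})$ times expanding smooth cutoffs. Their test function norms stay bounded. So $\mu$ integrates $e^{-\tau|p|}$ for every $\tau>0$. Therefore
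$$\psi(z)\Omega:=U(z)\hat f_0(P)^{-1}\psi(f_0)\Omega$$
is holomorphic in $\mathbb R^d+iV_+$, with boundary value $f\mapsto\psi(f)\Omega$.

Let $(\psi_a)$ be a multiplet with tensor representation $D$. For $x\in\mathcal R$ and $0<\operatorname{Im}s<\pi$, put
$$\xi(s)=\sum_bD(\Lambda_{-s})_{ab}\,\psi_b(\Lambda_sx)\Omega,\qquad\xi=\xi(i\pi/2).$$
Covariance gives $\xi(s+t)=e^{itK}\xi(s)$ for real $t$. The points $\Lambda_{i\pi/2}x$ form a set of uniqueness in the tube. So the vectors $\xi$, for all multiplets, indices $a$ and points $x$, are total.

**The right wedge.** Let $B\in\mathcal A(\mathcal R)'$. By affiliation, (H1) and (H2), the functions
$$\langle B^*\Omega,\xi(s)\rangle\quad(\operatorname{Im}s>0),\qquad\langle\xi(\bar s),B\Omega\rangle\quad(\operatorname{Im}s<0)$$
join to a function $h_B$ holomorphic in $|\operatorname{Im}s|<\pi$.

By the closed graph theorem, $B\mapsto h_B$ is continuous for locally uniform convergence. A real translation of $s$ amounts to a boost of $B$, which preserves $\mathcal A(\mathcal R)'$ and the norm. So $h_B$ is bounded on $|\operatorname{Im}s|\le\pi/2$.

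Let $\gamma\in C_c^\infty(\mathbb R)$. Write $\gamma(k)=\int g(t)e^{itk}dt$ and $\gamma^\sharp(k)=\overline{\gamma(-k)}$. The integrals of $gh_B$ over the two lines $\operatorname{Im}s=\pm\pi/2$ agree, so
$$\langle B^*\Omega,\gamma(K)e^{\pi K/2}\xi\rangle=\langle\gamma^\sharp(K)e^{\pi K/2}\xi,B\Omega\rangle.$$
Here products of functions of $K$ are understood as single bounded functions of $K$. Since this holds for all $B\in\mathcal A(\mathcal R)'$,
$$S\,\gamma(K)e^{\pi K/2}\xi=\gamma^\sharp(K)e^{\pi K/2}\xi.$$

The boosts preserve $\mathcal A(\mathcal R)$ and $\Omega$. Hence $K$ commutes strongly with $\Delta$, and $JKJ=-K$. Let $Z$ be the positive self-adjoint closure of $\Delta^{1/2}e^{\pi K}$. Applying $J$ and replacing $\gamma(k)$ by $\gamma(k)e^{\pi k/2}$, we obtain
$$Z\gamma(K)\xi=\gamma(K)J\xi.\tag{8}$$

**The left wedge.** Now let $B\in\mathcal A(\mathcal R)$. Since $\Lambda_{t+i\pi}x\in-\mathcal R$, the function $\langle B^*\Omega,\xi(s)\rangle$ continues across $\operatorname{Im}s=\pi$ to $\langle\xi(\bar s+2\pi i),B\Omega\rangle$. Repeat the argument on $\pi/2\le\operatorname{Im}s\le3\pi/2$, with $g(s-i\pi)$ in place of $g(s)$. It gives
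$$S^*\,\gamma(K)e^{-\pi K/2}\xi=\gamma^\sharp(K)e^{-\pi K/2}\xi.$$
As $S^*=J\Delta^{-1/2}$, this means
$$Z^{-1}\gamma(K)\xi=\gamma(K)J\xi.\tag{9}$$

By (8) and (9), the total set of vectors $\gamma(K)\xi$ lies in $\ker(Z-Z^{-1})=\ker(Z-1)$. So $Z=1$, which is BW. This completes the proof of Theorem B. ∎

## 7. Tempered fields do not suffice

The following example is in the spirit of Lutz's model, discussed in [Bos].

**Proposition 9.** *There is an additive net with no complete affiliated system of tempered fields.*

*Proof.* Take the generalized free field with one-particle space
$$\mathcal H_1=L^2\big(V_+,e^{(p^2)^{1/4}}dp\big).$$
Let $\mathcal K(O)\subset\mathcal H_1$ be the closure of the set of $\hat f$, where $f$ is real, of Gevrey class $3/2$, and supported in $O$. Let $\mathcal A(O)$ be generated by the Weyl operators of $\mathcal K(O)$. Gevrey partitions of unity show that this net is additive.

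Extend wave functions to $-V_+$ by $h(-p)=\overline{h(p)}$. On Fourier transforms of $L^2(-r,r)$, the $L^2$ norm outside a bounded interval is equivalent to the full norm. So if $h\in\mathcal K(O_r)$, then for almost every $\mathbf p$ the function $h(\cdot,\mathbf p)$ is the restriction of such a Fourier transform.

Let $\psi$ be affiliated and tempered. The one-particle part of $\psi(f)\Omega$ has the form $g\hat f$, with $(1+|p|)^{-N}g\in\mathcal H_1$ for some $N$. Choose a real delta sequence $f_n\in C_c^\infty(O_{1/n})$. Commutation with the Weyl operators of the symplectic complement of $\mathcal K(O_{1/n})$ gives $g\hat f_n\in\mathcal K(O_{1/n})$.

For almost every $\mathbf p$, let $h_n$ be the resulting entire extension of $g\hat f_n$ in $p^0$. The quotient $h_n/\hat f_n$ is independent of $n$, and $\hat f_n\to1$ locally uniformly. So this quotient extends $g(\cdot,\mathbf p)$ to a tempered function on $\mathbb R$.

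Since $h_n$ has type at most $1/n$, the inverse Fourier transform of this extension is supported at $0$. Thus $g(\cdot,\mathbf p)$ is a polynomial, and the weight in $\mathcal H_1$ forces it to vanish. Hence $\psi(f)\Omega\perp\mathcal H_1$ for every affiliated tempered field. ∎
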